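\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Stab}{\operatorname{Stab}}

\begin{document}
\title{Sharp Gaussian quantization inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal quadratic quantizers of a standard Gaussian vector $G$ in $\R^n$ for every number of points $k\le n+1$. Namely,
$$\E\min_{1\le i\le k}|G-c_i|^2\ \ge\ n-\frac{k}{k-1}\Big(\E\max_{1\le i\le k}Z_i\Big)^2$$
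for all $c_1,\dots,c_k\in\R^n$, where the $Z_i$ are independent standard normal variables. Equality holds only for a centered regular simplex of explicit radius. No assumption is made on the norms of the points or on the masses of their cells. The proof uses Ammari's slicing method to compare a Gaussian maximum with a maximum of independent, non-Gaussian variables. As an application, we prove the Standard Simplex Conjecture of Isaksson and Mossel for every number of parts and all sufficiently small positive correlations, uniformly in the dimension.
\end{abstract}
\maketitle

\section{Introduction}

The quantization problem for a random vector $G$ in $\R^n$ asks for the points $c_1,\dots,c_k$ which minimize
$$\E\min_{1\le i\le k}|G-c_i|^2 .$$
The minimizers are called optimal quantizers in information theory, and $k$-means or principal points in statistics. See \cite{GL,GN} for the general theory and \cite{Flury,TLF} for the statistical side. The basic example is the standard Gaussian measure $\gamma_n$. Here the case $k=2$ is elementary, the case $n=1$ is classical, and much is known as $k\to\infty$. For fixed $k\ge3$ and $n\ge2$, we know of numerical solutions only, such as the equilateral triangle in the plane.

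When $k\le n+1$ there is an obvious candidate, and it raises two questions:
\begin{itemize}
\item[(i)] Do the optimal points form a regular simplex?
\item[(ii)] Among partitions into $k$ parts of equal Gaussian measure, is the Voronoi partition of that simplex the most stable under noise?
\end{itemize}

Question (i) is the source coding counterpart of the Weak Simplex Conjecture of channel coding, which was recently proved by Mulgund \cite{Mulgund}; see also \cite{Mulgund2,SYXI}. His theorem concerns points of equal norm, and it answers (i) under that restriction. Such a restriction matters in this circle of problems. Under an average energy constraint the channel coding statement is false \cite{Steiner}.

Question (ii) is the Standard Simplex Conjecture of Isaksson and Mossel \cite{IM}, the Gaussian form of the Plurality is Stablest conjecture of \cite{KKMO}. For $k=2$ it is Borell's theorem \cite{Borell}. For $k=3$ and small correlation it was proved by Heilman \cite{Heilman}, and with a threshold independent of the dimension by Heilman and Tarter \cite{HT}. Its limit as the correlation tends to one is the multi-bubble problem solved by Milman and Neeman \cite{MN}, and its analogue for unequal measures is false \cite{HMN}. We are not aware of an earlier proof for $k\ge4$ at any correlation in $(0,1)$.

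Our starting point is the Gaussian correlation inequality of Royen \cite{Royen}, which Nakamura and Tsuji \cite{NT} extended to centered convex sets. Ammari \cite{Ammari} observed that the slice of $(K-a)^N$ by the subspace $\{\sum_j x_j=0\}$ is centered for every $K$ and $a$. Letting $N\to\infty$, he obtained Brunn--Minkowski and correlation inequalities with barycenter corrections.

In this paper we answer (i) completely, and (ii) for small correlations. We first apply the slicing method to half-spaces, which removes the angles between the points from the problem. We then solve the remaining problem for the norms by a likelihood ratio argument.

The closest earlier work is \cite{Mulgund}. We borrow from it the device of adding a common Gaussian variable to all scores. The function $H$ below also appears there, in an exponential tilting argument which plays the role of our Lemma \ref{lem:half}. The new ingredients are the comparison with independent variables for unequal norms and offsets, and the optimization in Section \ref{sec:ind}.

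\subsection{Quantizers, partitions and noise stability}
Let $k\ge2$. Throughout, $G$ is a standard Gaussian vector and $Z_1,\dots,Z_k$ are independent standard normal variables, with density $\varphi$ and distribution function $\Phi$. Put
$$Z^*=\max_i Z_i,\qquad \mu_k=\E Z^*,\qquad r_k=\frac k{k-1}\mu_k .$$

\begin{theorem}\label{thm:main}
For all $n\ge1$ and $c_1,\dots,c_k\in\R^n$,
$$\E\min_{1\le i\le k}|G-c_i|^2\ge n-\frac k{k-1}\mu_k^2 .$$
Equality holds if and only if the $c_i$ are the vertices of a regular $(k-1)$-simplex with center $0$ and circumradius $\sqrt{k/(k-1)}\,\mu_k$.
\end{theorem}

\begin{remark}\label{rem:sharp}
The left-hand side equals $n-2\mathcal G(c)$, where
$$\mathcal G(c)=\E\max_i\big(\langle G,c_i\rangle-\tfrac12|c_i|^2\big)$$
depends only on the Gram matrix of the $c_i$. So the inequality reads $\mathcal G(c)\le r_k\mu_k/2$. It is attained for $c_i=r_k(e_i-\one/k)\in\R^k$, where $\one=(1,\dots,1)$, since then $\mathcal G(c)=r_k\mu_k-\frac12r_k^2(1-\frac1k)$.
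\end{remark}

A \emph{partition} is a measurable map $f=(f_1,\dots,f_k):\R^n\to[0,1]^k$ with $\sum_if_i=1$. It is \emph{standard} if the $f_i$ are almost everywhere the indicators of the Voronoi cells of a centered regular $(k-1)$-simplex.

\begin{corollary}\label{cor:part}
Let $f$ be a partition, $p_i=\int f_i\,d\gamma_n$ and $m_i=\int xf_i\,d\gamma_n$. Then
$$\sum_{i:\,p_i>0}\frac{|m_i|^2}{p_i}\le\frac k{k-1}\mu_k^2,$$
with equality if and only if $f$ is standard.
\end{corollary}

Write $T_\rho u(x)=\E u(\rho x+\sqrt{1-\rho^2}\,G)$ and $\Stab_\rho(f)=\sum_i\int f_i\,T_\rho f_i\,d\gamma_n$.

\begin{theorem}\label{thm:ssc}
For every $k$ there is $\rho_k>0$ with the following property. Let $n\ge k-1$ and $0<\rho\le\rho_k$. Among partitions of $\R^n$ with $\int f_i\,d\gamma_n=1/k$ for all $i$, the maximizers of $\Stab_\rho$ are exactly the standard partitions.
\end{theorem}

The threshold $\rho_k$ is not explicit, and we make no claim about larger correlations. These results rest on the next inequality. Define
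$$\lambda(z)=\frac{\varphi(z)}{\Phi(z)},\qquad H(z)=z+\lambda(z),\qquad Y_i=H(Z_i).$$

\begin{theorem}\label{thm:comp}
Let $c_i\in\R^n$, $b_i\in\R$ and $r>0$, and put $\sigma_i=(|c_i|^2+r^2/k)^{1/2}$. Then
$$\E\max_i\big(\langle G,c_i\rangle-b_i\big)\le\E\max_i(\sigma_iY_i-b_i)-\frac{r\,r_k}k .$$
\end{theorem}

\subsection{Structure of the paper}
Section \ref{sec:comp} derives Theorem \ref{thm:comp} by slicing. In Section \ref{sec:ind} we maximize its right-hand side for the offsets that arise in quantization. Section \ref{sec:back} returns to Gaussian space and proves the remaining statements, with their equality cases.

\section{Proof of Theorem \ref{thm:comp}}\label{sec:comp}

We use the following form of the Gaussian correlation inequality.

\begin{theorem}[Nakamura--Tsuji \cite{NT}]\label{thm:NT}
If $K_1,\dots,K_k\subset\R^d$ are convex and $\int_{K_i}x\,d\gamma_d=0$ for every $i$, then $\gamma_d(\bigcap_iK_i)\ge\prod_i\gamma_d(K_i)$.
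\end{theorem}

We first record some facts about $H$. Given $Z_1\le z$, the variable $z-Z_1$ has density proportional to $e^{zu-u^2/2}$ on $(0,\infty)$. Its first three cumulants are therefore
\begin{equation}\label{eq:cum}
H,\qquad v:=H'=1-\lambda H,\qquad v'=\lambda(H^2-v).
\end{equation}
One has $0<v<1$ and $v'>0$ \cite{Sampford}. Thus $H$ is a convex increasing bijection from $\R$ onto $(0,\infty)$, and $v$ increases from $0$ to $1$. Integration by parts gives $\mu_k=k(k-1)\int\varphi^2\Phi^{k-2}$, so that
\begin{equation}\label{eq:rk}
\int_\R\varphi^2\Phi^{k-2}=\frac{r_k}{k^2},\qquad\E\lambda(Z^*)=\frac{r_k}k,\qquad\E\max_iY_i=r_k .
\end{equation}

\begin{lemma}\label{lem:half}
Let $a\in\R^d$, $z_i\in\R$, and $K_i=\{x:\langle x-a,u_i\rangle\le H(z_i)\}$ with $|u_i|=1$. Then
$$e^{|a|^2/2}\,\gamma_d\Big(\bigcap_{i=1}^kK_i\Big)\ge\prod_{i=1}^k\Phi(z_i)\,e^{\lambda(z_i)^2/2}.$$
\end{lemma}

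\begin{proof}
We follow \cite[Section 4.1]{Ammari}. Let $E_N=\{x\in(\R^d)^N:\sum_jx_j=0\}$, with standard Gaussian measure $\gamma_{E_N}$, and let $C_N(K,a)=E_N\cap(K-a)^N$. On $E_N$ we have $\sum_j|a+x_j|^2=N|a|^2+\sum_j|x_j|^2$. Hence
$$\gamma_{E_N}(C_N(K,a))=(2\pi)^{d/2}e^{N|a|^2/2}\gamma_d(K)^N\,p_N(0),$$
where $p_N$ is the density of $N^{-1/2}\sum_j(X_j-a)$, and the $X_j$ are independent with law $\gamma_d$ conditioned on $K$. This law has a bounded density, so $p_N(0)=O(N^{d/2})$. If $a$ is its barycenter, then $p_N(0)$ has a positive limit by the local central limit theorem. Therefore
\begin{equation}\label{eq:slice}
\limsup_{N\to\infty}\gamma_{E_N}(C_N(K,a))^{1/N}\le e^{|a|^2/2}\gamma_d(K),
\end{equation}
with convergence and equality when $a$ is the Gaussian barycenter of $K$.

Each $C_N(K_i,a)$ is convex and invariant under permutations of the $N$ blocks. The only vector of $E_N$ fixed by these permutations is $0$, so the set is centered. Theorem \ref{thm:NT} gives
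$$\gamma_{E_N}\Big(C_N\Big(\bigcap_iK_i,a\Big)\Big)\ge\prod_i\gamma_{E_N}(C_N(K_i,a)).$$
The half-space $K_i'=\{\langle x,u_i\rangle\le z_i\}$ has barycenter $a_i=-\lambda(z_i)u_i$, and $K_i'-a_i=K_i-a$. So $C_N(K_i,a)=C_N(K_i',a_i)$. Take $N$-th roots, and apply \eqref{eq:slice} on the left and its equality case on the right.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Put $\tilde c_i=(c_i,r/\sqrt k)\in\R^{n+1}$, so that $|\tilde c_i|=\sigma_i$. With $\tilde G$ standard Gaussian in $\R^{n+1}$, let
$$W=\max_i\big(\langle\tilde G,\tilde c_i\rangle-b_i\big),\qquad S=\max_i(\sigma_iY_i-b_i).$$
The last coordinate adds the same centered variable to all scores, so $\E W$ is the left-hand side of the theorem.

Fix $z\in\R$. Define $s(z)$ by $\PP(S\le s(z))=\Phi(z)^k$, and define $z_i$ by $\sigma_iH(z_i)=s(z)+b_i$. Then $\prod_i\Phi(z_i)=\Phi(z)^k$. Lemma \ref{lem:half}, with $a=(0,-\sqrt k\,\lambda(z))$ and $u_i=\tilde c_i/\sigma_i$, yields
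$$\PP\big(W\le s(z)-r\lambda(z)\big)\ge\Phi(z)^k\exp\Big(\frac12\sum_i\lambda(z_i)^2-\frac k2\lambda(z)^2\Big).$$
As a function of $-\log\Phi$, the quantity $\lambda^2/2$ has derivative $1-v$, which is increasing in $-\log\Phi$. By Jensen's inequality the exponent is nonnegative, and so
\begin{equation}\label{eq:quant}
\PP\big(W\le s(z)-r\lambda(z)\big)\ge\PP(Z^*\le z)\qquad\text{for all }z\in\R.
\end{equation}
This bounds every quantile of $W$. Integrating the quantiles gives $\E W\le\E S-r\,\E\lambda(Z^*)$, and \eqref{eq:rk} finishes the proof.
\end{proof}

\section{Optimization in the independent model}\label{sec:ind}

This section proves the following statement.

\begin{proposition}\label{prop:ind}
For all $\sigma_1,\dots,\sigma_k\ge0$,
$$\E\max_i\Big(\sigma_iY_i-\frac{\sigma_i^2}2\Big)\le\frac{r_k^2}2,$$
with equality if and only if $\sigma_1=\dots=\sigma_k=r_k$.
\end{proposition}

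\subsection{Estimates for the law of $H(Z_1)$}
Let $F$ be the distribution function of $Y_1$. For $h>0$ set
$$L(h)=-\log F(h),\qquad\eta=-L',\qquad q=-\eta'/\eta,\qquad\zeta(h)=h\eta(h).$$
Decimal constants in the formulas below are exact.

\begin{lemma}\label{lem:est}
On $(0,\infty)$:
\begin{itemize}
\item[(i)] $hq(h)\ge2.9$ and $q(h)\ge\max\{2,h\}$;
\item[(ii)] $\zeta$ is decreasing and convex;
\item[(iii)] $-q'(h)\le\min\{-\eta'(h),\,-\zeta'(h),\,2.75\,h^{-2.9}\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $h=H(z)$ and $w=1-v$, and define $Q>0$ by $h^2=v+Qv^2$. From \eqref{eq:cum} and $\eta=\lambda/v$ we get
$$\zeta=\frac wv,\qquad h\frac{dv}{dh}=Qvw,\qquad\zeta'=-Q\eta,\qquad hq=1+Q,$$
$$vh\frac{dQ}{dh}=\mathcal R(v,Q):=2-Q+3Qv-2Q^2vw .$$
As $z\to-\infty$, the conditional law of $(z-Z_1)/h$ tends to the standard exponential law, together with its moments. Hence $Q=hv'(z)/(wv^2)\to2$.

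\emph{Bounds for $Q$.} As a function of $v\in(0,1)$, $Q$ solves $v^2w\,dQ/dv=\mathcal R/Q$, and $\mathcal R/Q$ is decreasing in $Q$. For a positive, continuous, piecewise smooth function $U(v)$ put $\mathcal E(U)=\mathcal R(v,U)-v^2wUU'$. If $\mathcal E(U)\ge0$ and $U(0+)\le2$, then $Q\ge U$, because $Q-U$ is nondecreasing on any interval where it is negative. The same holds with all inequalities reversed. Now
\begin{gather*}
\mathcal E(1.9)=0.1-1.52v+7.22v^2>0,\qquad\mathcal E(2w)\ge2v(1+3w-4w^3)\ge0,\\
\mathcal E(3v)=2-3v+9v^2-27v^3w\ge2-7v+9v^2>0 .
\end{gather*}
For the upper bound, let $\overline Q=2$ for $v\le\frac14$ and $\overline Q=1.4+0.45/w$ for $v\ge\frac14$. In the first range $\mathcal E(\overline Q)=8v^2-2v\le0$. In the second, with $u=v-\frac12$,
$$w^2\mathcal E(\overline Q)=-0.003125+0.05u-u^2(1.0725+1.61u-3.92u^2)\le-0.003125+0.05u-0.4u^2<0 .$$
Therefore
\begin{equation}\label{eq:Q}
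\max\{1.9,\,3v,\,2-2v\}\le Q\le\overline Q .
\end{equation}

(i) We have $hq=1+Q\ge\max\{2.9,h^2\}$. The bound $q\ge2$ means $(1+Q)^2-4v-4Qv^2\ge0$. This expression increases with $Q$ for $Q\ge3v$, and at $Q=3v$ it equals $1+2v+9v^2-12v^3\ge0$.

(ii) The function $Q\eta$ is nonincreasing if $\mathcal R\le vQ(1+Q)$, that is, if
$$2-Q\le vQ\big((3-2v)Q-2\big).$$
This is clear for $Q\ge2$. If $Q<2$, then $v<\frac23$ and $Q\ge1.9$, so the right-hand side is at least $2v\ge2-Q$.

(iii) We have $-h^2q'=M:=1-2Q+(Q-2)/v+2Q^2w$, and we must show
\begin{equation}\label{eq:three}
M\le(1+Q)\zeta,\qquad M\le hQ\zeta,\qquad h^{0.9}M\le2.75 .
\end{equation}
Fix $v$, and regard $M$ and $h=(v+Qv^2)^{1/2}$ as functions of $Q\in(0,\overline Q]$. Then
$$2Q^{5/2}\,\partial_Q(MQ^{-3/2})=3(2/v-1)-Q(1/v-2)+2wQ^2>0,$$
since $\overline Q<3$ for $v\le\frac12$. So $M/(1+Q)$, $M/(hQ)$ and $h^{0.9}M$ increase with $Q$ wherever they are positive. It thus suffices to check \eqref{eq:three} at $Q=\overline Q$, assuming $M>0$. We use $h^{0.9}\le0.55+0.45h^2$.

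Let $v\le\frac14$. Then $M=5-8v$ and $v\le h^2\le1.5v$. The three claims follow in turn from
$$3w/v\ge9,\qquad2w-\sqrt v\,M=(1-2\sqrt v)(2-\sqrt v-4v)\ge0,\qquad(0.55+0.675v)(5-8v)\le2.75 .$$

Let $v\ge\frac14$. Then $M=0.72+3.92w-0.15/v-0.045/w$. Since $1/w\ge10-25w$,
$$v\big((1+Q)\zeta-M\big)=3.92w^2-0.8w-0.165+0.045/w\ge3.92w^2-1.925w+0.285>0 .$$
Next, $1/w\ge4v$ gives $h^2-(0.15+1.7v)^2\ge v(1.8v^2-1.49v+0.49)-0.0225>0$, as the quadratic exceeds $0.18$. With $v/w\ge4v-1$ we obtain
\begin{align*}
v(hQ\zeta-M)&=h(1.85-1.4v)+0.15-4.64v+3.92v^2+0.045v/w\\
&\ge0.3825-1.525v+1.54v^2>0 .
\end{align*}
Finally, $w(0.55+0.45h^2)=0.55-0.1v+0.3825v^2-0.63v^3$ is decreasing. It is below $0.54$ at $v=\frac14$ and below $0.48$ at $v=0.64$. The concave function $M$ lies under its tangent $0.54+3.5w$ at $v=\frac12$, so $M\le5w$ for $v\le0.64$. For all $v\ge\frac14$ we have $M\le0.57+3.77w-0.045/w\le5.6w$. Both $0.54\cdot5$ and $0.48\cdot5.6$ are less than $2.75$.
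\end{proof}

We note some consequences. By (i), $h^{2.9}\eta(h)$ is nonincreasing, $L$ is convex, and
\begin{equation}\label{eq:etaL}
\eta(h)=\int_h^\infty q\eta\ge\max\{2,h\}\,L(h).
\end{equation}
By (iii), the density $F'=\eta F$ is log-concave, since $(\log F')''=\eta'-q'\le0$.

\subsection{Maximizers have equal coordinates}

\begin{proof}[Proof of Proposition \ref{prop:ind}]
Allow $\sigma_i=\infty$, meaning that the $i$-th term is $-\infty$. Each term is at most $Y_i^2/2$, so by Fatou's lemma the functional is upper semicontinuous on $[0,\infty]^k$ and has a maximizer. We show that the finite coordinates of any maximizer coincide. This suffices. Indeed, if $l$ coordinates equal $\sigma$ and the others are infinite, the value is $\sigma\,\E\max_{i\le l}Y_i-\sigma^2/2$, which is largest exactly for $l=k$ and $\sigma=r_k$.

Discard the infinite coordinates, keep the letter $k$ for the number of remaining ones, and assume for contradiction that
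$$\sigma:=\sigma_1\le\dots\le\sigma_k=\sigma+\epsilon,\qquad\epsilon>0 .$$

\emph{Step 1: consequences of maximality.} Let $S=\max_i(\sigma_iY_i-\sigma_i^2/2)$ and let $I$ be an index attaining the maximum. Keeping $I$ fixed and varying $\sigma_i$ shows that
\begin{equation}\label{eq:stat}
\sigma_i=\E(Y_i\mid I=i)
\end{equation}
whenever $\PP(I=i)>0$. For each $i$ this probability is positive if ties are broken in favour of $i$, because $Y_1$ has full support in $(0,\infty)$. Hence all $\sigma_i$ are positive, ties have probability zero, and \eqref{eq:stat} holds for all $i$. Given $I=i$, the variable $Y_i$ has density proportional to
$$\nu_i(y)=F'(y)\prod_{j\ne i}F\Big(\frac{\sigma_iy+(\sigma_j^2-\sigma_i^2)/2}{\sigma_j}\Big).$$
The product is nondecreasing, so $\sigma\ge\E Y_1\ge H(0)>\frac34$.

The function $\nu_i$ is log-concave. A log-concave random variable exceeds its mean with probability at least $1/e$ (Gr\"unbaum's inequality, see \cite[Lemma 5.4]{LV}). So $\PP(S>\sigma_i^2/2\mid I=i)\ge1/e$ for every $i$, and $\PP(S\le\sigma^2/2)\le1-1/e$. With $h_j=(\sigma^2+\sigma_j^2)/(2\sigma_j)$, this gives
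\begin{equation}\label{eq:mass}
\sum_{j\ge2}L(h_j)\ge\kappa(\sigma):=-\log(1-1/e)-L(\sigma).
\end{equation}

\emph{Step 2: a likelihood ratio.} We shall prove that $\nu_1(y)/\nu_k(y+\epsilon)$ is nondecreasing on $(0,\infty)$. This implies $\E(Y_k-\epsilon\mid I=k,\,Y_k>\epsilon)\le\E(Y_1\mid I=1)=\sigma$. Since $\nu_k$ also charges $(0,\epsilon)$, we then get $\E(Y_k\mid I=k)<\sigma+\epsilon$, contradicting \eqref{eq:stat}.

Fix $y>0$ and put
$$y'=y+\epsilon,\qquad\bar y=y+\frac\epsilon2,\qquad R=\frac{y'}y,\qquad t=\frac{\sigma_k}\sigma,\qquad x=\frac{t-1}{t+1},$$
$$\alpha_j=\frac{\sigma y+(\sigma_j^2-\sigma^2)/2}{\sigma_j},\qquad\alpha_j'=\alpha_j+\frac{\epsilon\bar y}{\sigma_j},\qquad V_j=\frac\sigma{\sigma_j}\big(\eta(\alpha_j)-t\eta(\alpha_j')\big).$$
Note that $\alpha_1=y$ and $\alpha_k'=y'$. Taking the logarithmic derivative of the ratio, we must show
\begin{equation}\label{eq:goal}
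\sum_{j=1}^kV_j\ge A:=q(y)-q(y').
\end{equation}
We have $\alpha_j'/\alpha_j\ge y'/\alpha_k=(1+x)/(1-x/R)$. Lemma \ref{lem:est}(i) therefore gives
\begin{equation}\label{eq:theta}
V_j\ge\frac\sigma{\sigma_j}\eta(\alpha_j)\Big(1-\frac1\Theta\Big),\qquad\Theta:=\frac1t\Big(\frac{y'}{\alpha_k}\Big)^{2.9}=\frac{(1+x)^{1.9}(1-x)}{(1-x/R)^{2.9}} .
\end{equation}

Every $V_j$ is nonnegative. If $t\le\frac72$, this follows from \eqref{eq:theta}, since the log-concave function $(1+x)^{1.9}(1-x)$ is at least $1$ at $x=0$ and at $x=\frac59$. If $t\ge\frac72$, then $q\ge2$ gives
$$\log\frac{\eta(\alpha_j)}{\eta(\alpha_j')}\ge\frac{\epsilon^2}{\sigma_k}\ge\frac34\cdot\frac{(t-1)^2}t\ge\log t .$$
Moreover $\alpha_1'\ge ty$, so Lemma \ref{lem:est}(ii) and (iii) give
\begin{equation}\label{eq:own}
V_1\ge\frac{\zeta(y)-\zeta(\alpha_1')}y\ge s\big(\zeta(y)-\zeta(y')\big)\ge s\max\{A,0\},\qquad s:=\frac{\min\{1,\bar y/\sigma\}}y .
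\end{equation}
We may thus assume $s<1$.

\emph{Step 3: the case $\bar y\ge\sigma$.} Here $y>1$, so $\bar y\ge1+\sigma(t-1)/2$. Write $\alpha_1'-\alpha_k=(t-1)D$, where $D=\bar y(1+1/t)-\sigma$. If $\sigma\ge1$, then $D\ge\bar y/t\ge t^{-1/2}$. If $\sigma\le1$, then
$$D\ge\big(1+\sigma(t-1)/2\big)(1+1/t)-\sigma\ge1,$$
as one checks at $\sigma=0$ and $\sigma=1$. In both cases $\alpha_1'-\alpha_k\ge(t-1)/\sqrt t\ge\log t$. Since $q\ge2$, we get $\eta(\alpha_k)\ge t^2\eta(\alpha_1')$. By Lemma \ref{lem:est}(iii),
$$V_1+V_k=\eta(y)-\eta(y')+t^{-1}\eta(\alpha_k)-t\eta(\alpha_1')\ge\eta(y)-\eta(y')\ge A .$$

\emph{Step 4: the case $\bar y<\sigma$.} Put $\beta=\bar y/y=(R+1)/2$. Then $s=\beta/\sigma$, so $1<\beta<\sigma$. From $\epsilon=2\bar y(1-1/\beta)$ we see that $x<\frac12$, and that $x<\frac13$ if $\sigma\le2$. Let
$$m=\frac{h_k}\sigma=\frac{1+x^2}{1-x^2}\ge e^{2x^2}.$$
Since $y<\sigma$, we have $h_j/\alpha_j\ge h_k/\alpha_k\ge1$. Also $\max\{2,h_j\}/\sigma_j\ge\max\{2,h_k\}/\sigma_k$. Combining $\eta(\alpha_j)\ge\eta(h_j)(h_j/\alpha_j)^{2.9}$ with \eqref{eq:etaL} and \eqref{eq:theta} gives
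$$V_j\ge L(h_j)\max\{2,\sigma m\}\Big(\frac{\sigma m}{y'}\Big)^{2.9}(\Theta-1).$$
On $[0,\frac12]$, Taylor's formula gives $(1+x)^{1.9}\ge1+1.9x+0.84x^2$. Hence
$$\Theta-1\ge x\Big(0.9-1.48x+\frac{2.9}R\Big),\qquad\text{where }x=\frac{\epsilon(1-x)}{2\sigma}.$$

Let $\omega(x)=(1-x)e^{5.8x^2}$ for $x\le\frac13$ and $\omega(x)=(1-x)e^{7.8x^2}$ for $\frac13<x\le\frac12$. As $x>\frac13$ forces $\sigma>2$, we have $\max\{2,\sigma m\}\,m^{2.9}(1-x)\ge\max\{2,\sigma\}\,\omega(x)$. Furthermore
$$\omega(x)\ge(1-x)(1+5.8x^2)\ge0.95,\qquad\omega(x)(0.9-1.48x)\ge\tfrac12 .$$
To see the last bound, replace $x^2$ by the smaller quantity $0.6x-0.09$ on $[0,\frac13]$, and by $0.8x-0.16$ on $[\frac13,\frac12]$. The resulting functions are log-concave. Their endpoint values exceed $0.53$ and $0.51$ on the first interval, and $0.62$ and $0.51$ on the second. Summing over $j$ with \eqref{eq:mass}, we find
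\begin{equation}\label{eq:others}
\sum_{j\ge2}V_j\ge\kappa(\sigma)\max\{2,\sigma\}\,\sigma^{1.9}\,\frac{\epsilon}{(y')^{2.9}}\Big(\frac14+\frac{1.37}R\Big).
\end{equation}

On the other hand, Lemma \ref{lem:est}(iii) and $(R^{1.9}-1)/1.9\le(R^2-1)/2$ give
$$A\le\bar A:=2.75\,\epsilon\,(y')^{-2.9}R\beta .$$
By the AM--GM inequality, $\beta\ge\frac52(R/4)^{4/5}$ and $R/4+1.37\ge\sqrt{1.37R}$. So $\beta^{1.9}(R/4+1.37)\ge0.81R^2$, and \eqref{eq:others} becomes
$$\sum_{j\ge2}V_j\ge\frac{0.29\,\kappa(\sigma)\max\{2,\sigma\}}{\sigma s^{2.9}}\,\bar A .$$
In view of \eqref{eq:own}, it remains to check that
\begin{equation}\label{eq:last}
0.29\,\kappa(\sigma)\max\{2,\sigma\}\ge\sigma s^{2.9}(1-s)\qquad\text{for }1/\sigma<s<1 .
\end{equation}

The function $\kappa$ is increasing and concave. From $H(0.48)<1$, $H(0.85)<1.2$ and $H(1.9)<2$, together with $\Phi(0.48)>0.6843$, $\Phi(0.85)>0.8023$ and $\Phi(1.9)>0.9712$, we get
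$$\kappa(1)>0.079,\qquad\kappa(1.2)>0.238,\qquad\kappa(2)>0.429 .$$
Always $s^{2.9}(1-s)<0.11$. This proves \eqref{eq:last} for $\sigma\ge2$. It also proves it on $[1.2,2]$, since $0.58\,\kappa(\sigma)\ge0.11\sigma$ at both endpoints. Finally, let $\sigma=1+u$ with $0<u\le0.2$. Since $s^{2.9}(1-s)$ decreases on $[\frac34,1]$, the right-hand side of \eqref{eq:last} is at most
$$u(1+u)^{-2.9}\le\frac u{1+2.9u}\le0.03+\frac u2 .$$
The concave function $0.58\,\kappa(1+u)$ exceeds this at $u=0$ and $u=0.2$, hence in between. This proves \eqref{eq:goal} and the proposition.
\end{proof}

\section{From the independent model to Gaussian space}\label{sec:back}

From now on $r=r_k$.

\subsection{Quantizers and their equality cases}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:comp} with $b_i=|c_i|^2/2=\sigma_i^2/2-r^2/(2k)$. By Proposition \ref{prop:ind},
$$\mathcal G(c)\le\frac{r^2}2+\frac{r^2}{2k}-\frac{r^2}k=\frac{r\mu_k}2 .$$
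By Remark \ref{rem:sharp}, this is the required inequality, and the regular simplex attains it.

Suppose that equality holds. Then all $\sigma_i$ equal $r$. One may now quote the equality case in \cite{Mulgund,SYXI}, or argue as follows. The quantile bound \eqref{eq:quant} must be exact for almost every $z$. So the standard normal variables $X_i=\langle\tilde G,\tilde c_i\rangle/r$ have a maximum with the law of $Z^*$. With $p=1-\Phi(z)$ and $i\ne j$,
$$\PP(X_i>z,\ X_j>z)\le kp-\PP(\max_lX_l>z)=kp-1+(1-p)^k\le k^2p^2 .$$
For positively correlated normal variables, the left-hand side divided by $p^2$ tends to infinity with $z$. Hence $\langle\tilde c_i,\tilde c_j\rangle\le0$ for all $i\ne j$. But
$$kr^2+\sum_{i\ne j}\langle\tilde c_i,\tilde c_j\rangle=\Big|\sum_i\tilde c_i\Big|^2\ge kr^2,$$
so the $\tilde c_i$ are orthogonal. Thus $\langle c_i,c_j\rangle=r^2(\delta_{ij}-1/k)$, as claimed.
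\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:part}]
Take $c_i=m_i/p_i$. If $p_i=0$, let $c_i$ repeat one of the other points. Then
\begin{equation}\label{eq:dual}
\frac12\sum_{i:\,p_i>0}\frac{|m_i|^2}{p_i}=\int\sum_if_i(x)\big(\langle x,c_i\rangle-\tfrac12|c_i|^2\big)\,d\gamma_n(x)\le\mathcal G(c)\le\frac{r\mu_k}2 .
\end{equation}
Equality forces the $c_i$ to form a centered regular simplex and $f$ to be its Voronoi partition. Conversely, the standard partition $\{x_i=\max_jx_j\}$ of $\R^k$ has $p_i=1/k$ and $m_i=\frac rk(e_i-\one/k)$, which gives equality.
\end{proof}

\subsection{Noise stability at small correlation}

\begin{proof}[Proof of Theorem \ref{thm:ssc}]
The constants $c,C>0$ depend only on $k$, and $\rho\le\frac14$. After adding a dummy variable we may assume $n\ge k$. Let $f$ have equal masses, and let $m$ be the $k\times n$ matrix with rows $m_i$. These rows sum to zero. With $P=I_k-\one\one^T/k$, the polar decomposition therefore reads
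$$m=\frac rk(P+B)O,\qquad OO^T=I_k,\quad B=B^T,\quad B\one=0,\quad P+B\ge0 .$$
Put $Z=Ox$, a standard Gaussian vector in $\R^k$ under $\gamma_n$. Let $I$ be the index of its largest coordinate, let $\ell_j=Z_I-Z_j$, and let $g$ be the standard partition $g_i=1_{\{I=i\}}$. We show that
$$\Delta:=\rho^{-1}\big(\Stab_\rho(g)-\Stab_\rho(f)\big)$$
is positive for small $\rho$, unless $f=g$ almost everywhere. Below, $\|B\|$ is the Hilbert--Schmidt norm.

\emph{Step 1: reduction to small $B$.} The matrix $B$ lies in a compact set independent of $n$. By Theorem \ref{thm:main}, the continuous function $B\mapsto\mathcal G(r(P+B))$ is maximal only at $B=0$. So by \eqref{eq:dual}, for every $b>0$ there is $\delta>0$ such that $\|B\|\ge b$ implies $\sum_i|m_i|^2\le r\mu_k/k-\delta$. The Hermite expansion then gives $\Delta\ge\delta-\rho$. We may therefore assume that $\|B\|$ is smaller than any prescribed constant.

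Let $u=f-g$. It has mean zero, and its first Hermite level has squared norm $(r/k)^2\|B\|^2$. Set
$$D_j=\rho^{-1}\sum_ig_i\,(T_\rho g_i-T_\rho g_j),\qquad J=\int\sum_jf_jD_j\,d\gamma_n=-\rho^{-1}\langle u,T_\rho g\rangle .$$
Expanding the quadratic form $\Stab_\rho$ at $g$, we find
\begin{equation}\label{eq:Delta}
\Delta=2J-\rho^{-1}\langle u,T_\rho u\rangle\ge2J-\frac{r^2}{k^2}\|B\|^2-16\rho\,\|T_{1/2}u\|_2^2 .
\end{equation}

\emph{Step 2: lower bounds for $D_j$.} For $y\in\R^k$, let $\pi_i(y)$ be the probability that the largest coordinate of $y+G$ is the $i$-th. Then $T_\rho g_i=\pi_i(\rho Z/\sqrt{1-\rho^2})$. The function $\pi_i-\pi_j$ vanishes on $\{y_i=y_j\}$, has gradient $\frac rk(e_i-e_j)$ at $0$, and has bounded Hessian. Hence
$$\pi_i(y)-\pi_j(y)=(y_i-y_j)\big(r/k+O(|y|)\big).$$

If $y_i=\max_ly_l$, we also have $\pi_i(y)-\pi_j(y)\ge c\min\{y_i-y_j,1\}$. By monotonicity in $y_j$, it suffices to treat $y_i-y_j\le1$. Condition on $G_i+G_j$ and on the $G_l$ with $l\ne i,j$. The two events become $\{U>a\}$ and $\{U<-a\}$, where $U=y_i-y_j+G_i-G_j$ and $a\ge0$. The difference of their probabilities is always nonnegative, and it is at least $c(y_i-y_j)$ when $a=0$. Finally, $a=0$ when the average of the $i$-th and $j$-th coordinates of $y+G$ exceeds all the others, which has probability at least $c$.

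Consequently, for any $\varepsilon\in(0,\frac12)$ and all $\rho$ small in terms of $k$ and $\varepsilon$,
\begin{equation}\label{eq:D}
\frac krD_j\ge\tilde\ell_j:=\begin{cases}(1-\varepsilon)\ell_j,&|Z|\le1/\varepsilon,\\ c\min\{\ell_j,1\},&|Z|>1/\varepsilon.\end{cases}
\end{equation}

\emph{Step 3: the first level.} Let $\tau$ be the probability measure on $\R$ with density proportional to $\varphi^2\Phi^{k-2}$, and let $\bar H=\int H\,d\tau$. Since $H$ is $1$-Lipschitz, the Brascamp--Lieb variance inequality gives $\operatorname{Var}_\tau H\le\frac12$. Put $d_i=B_{ii}$ and $\xi_i=(BZ)_i-\bar Hd_i$. As $u$ has mean zero, \eqref{eq:D} gives
\begin{equation}\label{eq:lev1}
\frac rk\|B\|^2=\langle u,\xi\rangle=\int\sum_jf_j(\xi_j-\xi_I)\,d\gamma_n\le\frac krJ+\E\sum_j(\xi_j-\xi_I-\tilde\ell_j)_+ .
\end{equation}
Let $\tau_{ij}$ be the measure on the wall $\{Z_i=Z_j=z=\max_lZ_l\}$ with density $\varphi(z)^2\prod_{l\ne i,j}\varphi(Z_l)$. By \eqref{eq:rk} its mass is $r/k^2$. On each cell $\{I=i\}$, rescale $\ell_j$ by $\|B\|$ and integrate in that variable. Since $|\xi|\le C\|B\|(1+|Z|)$, dominated convergence shows that the last term of \eqref{eq:lev1} is at most
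$$\frac12\sum_{i<j}\int(\xi_i-\xi_j)^2\,d\tau_{ij}+\frac r{4k^2}\|B\|^2,$$
provided that first $\varepsilon$ and then $\|B\|$ are small enough.

Under the normalized measure $\tau_{ij}$, the level $z$ has law $\tau$. Given $z$, the other coordinates are independent, with mean $-\lambda(z)$ and variance $v(z)<1$. Using $B=B^T$ and $B\one=0$, the conditional mean of $\xi_i-\xi_j$ is $(H(z)-\bar H)(d_i-d_j)$. Its conditional variance is at most $\sum_{l\ne i,j}(B_{il}-B_{jl})^2$. Moreover,
$$\sum_{i<j}\sum_{l\ne i,j}(B_{il}-B_{jl})^2=(k-1)\|B\|^2-k|d|^2,\qquad\sum_{i<j}(d_i-d_j)^2\le k|d|^2 .$$
Thus $\sum_{i<j}\int(\xi_i-\xi_j)^2\,d\tau_{ij}\le r(k-1)k^{-2}\|B\|^2$, and \eqref{eq:lev1} yields
\begin{equation}\label{eq:J1}
\frac{r^2}{k^2}\|B\|^2\le\frac{4k}{2k+1}\,J .
\end{equation}

\emph{Step 4: the higher levels.} Let $\phi\in L^2(\gamma_n;\R^k)$ and $\psi=T_{1/2}\phi$. As in \eqref{eq:lev1},
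$$\langle T_{1/2}u,\phi\rangle=\langle u,\psi\rangle\le CJ+\sum_{i\ne j}\E\big(|\psi_i-\psi_j|-\min\{|Z_i-Z_j|,1\}\big)_+ .$$
Outside the slab $\{|Z_i-Z_j|\le1\}$, the integrand is at most $|\psi_i-\psi_j|^2$. Its integral along a segment crossing the slab orthogonally is at most $C\sup|\psi_i-\psi_j|^2$, the supremum being over that segment. By the one-dimensional Sobolev inequality, the whole sum is at most $C(\|\psi\|_2^2+\|\nabla\psi\|_2^2)\le C\|\phi\|_2^2$. Taking for $\phi$ a small multiple of $T_{1/2}u$ gives $\|T_{1/2}u\|_2^2\le CJ$.

Together with \eqref{eq:Delta} and \eqref{eq:J1}, this gives
$$\Delta\ge\Big(\frac2{2k+1}-C\rho\Big)J .$$
By \eqref{eq:D}, $J>0$ unless $f=g$ almost everywhere. All standard partitions have the same stability, so the proof is complete.
\end{proof}

\end{document}
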